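\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\title[Density of Area-Minimizing Hypersurfaces]{Sharp Lower Bounds on Density for Area-Minimizing Hypersurfaces with Arbitrary Singular Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the density of an area-minimizing hypersurface from below in terms of the local homotopy groups of its complement. The constants are the best ones independent of dimension. Nothing is assumed about the singular set, which answers a question of Ilmanen and White.
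\end{abstract}

\maketitle

\section{Introduction}
In this paper, we determine how large the density of an area-minimizing hypersurface must be if its complement has nontrivial local homotopy in a given degree. The \emph{density} of a hypersurface $\Sigma\subset\R^{n+1}$, $n\geq 2$, at a point $x$ is
\[
\Theta(\Sigma,x)=\lim_{r\to0}\frac{\cH^n(\Sigma\cap B_r(x))}{\omega_nr^n},
\]
where $\omega_n$ is the volume of the unit ball of $\R^n$. We call the quotient on the right an \emph{area ratio}. For a cone $\cC$ with vertex $0$ we write $\Theta(\cC)=\Theta(\cC,0)$.

The relevant thresholds are the Colding--Minicozzi entropies \cite{CM} of round spheres,
\[
\lambda(\Sp^k)=\Big(\frac{k}{2\pi e}\Big)^{k/2}\cH^k(\Sp^k).
\]
These are also the Gaussian densities of the shrinking cylinders $\Sp^k\times\R^{n-k}$. Stone \cite{Stone} showed that
\begin{equation}\label{StoneEqn}
1.52\approx\lambda(\Sp^1)>\lambda(\Sp^2)>\lambda(\Sp^3)>\cdots\to\sqrt2.
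\end{equation}

Ilmanen and White \cite[Theorem 2]{IW} proved that $\Theta(\cC)\geq\lambda(\Sp^k)$ when $\cC$ is an area-minimizing hypercone \emph{with an isolated singularity} and a component of its complement has nontrivial $k$-th homotopy group. Problem 2 in the list that ends their paper asks whether one may drop the hypothesis that $\cC$ is minimizing, or the hypothesis that its singularity is isolated. Bernstein and Wang \cite{BW} obtained results in the first direction, for cones with smooth links. We settle the second.

\begin{thm}\label{ConeThm}
Let $1\leq k\leq n$, and let $\cC\subset\R^{n+1}$ be an area-minimizing hypercone with arbitrary singular set. If some component of $\R^{n+1}\setminus\cC$ has nontrivial $k$-th homotopy group, then
\[
\Theta(\cC)\geq\lambda(\Sp^k).
\]
\end{thm}

We deduce this from a uniform local statement in which no cone appears. Given a function $a\geq0$, we say that a set $E$ is \emph{$a$-minimizing} in an open set $W$ if
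\[
P(E;U)\leq P(F;U)+\int_{E\Delta F}a\qquad\text{whenever }E\Delta F\Subset U\Subset W.
\]
Here $P$ denotes perimeter, and $E$ is always taken to be the standard open representative. The case $a=0$ is that of area-minimizing boundaries. Positive constants $a$ allow, for example, isoperimetric regions.

\begin{thm}\label{LocalThm}
Let $1\leq k\leq n$ and $\Lambda<\lambda(\Sp^k)$. There is $\sigma=\sigma(n,k,\Lambda)\in(0,1)$ with the following property. If $E\subset B_1\subset\R^{n+1}$ is $\sigma$-minimizing in $B_1$ and
\[
\cH^n(\partial E\cap B_1)\leq\Lambda\omega_n,
\]
then for $1\leq j\leq k$ every continuous map $\Sp^j\to E\cap B_\sigma$ is null-homotopic in $E$.
\end{thm}

\begin{cor}\label{MainCor}
Let $1\leq j\leq k\leq n$.
\begin{enumerate}
\item Suppose $E$ is $a$-minimizing near $x\in\partial E$ for some constant $a$, and $\Theta(\partial E,x)<\lambda(\Sp^k)$. Then there is $\sigma>0$ such that, for all small $r$, every map $\Sp^j\to E\cap B_{\sigma r}(x)$ is null-homotopic in $E\cap B_r(x)$.
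\item Suppose $\partial E$ is area-minimizing in $\R^{n+1}$ and its density at infinity is less than $\lambda(\Sp^k)$. Then every component of $\R^{n+1}\setminus\partial E$ has trivial $j$-th homotopy group.
\end{enumerate}
\end{cor}

Thus an area-minimizing boundary has locally simply connected sides wherever its density is below $\sqrt{2\pi/e}$, however complicated its singular set may be.

No constant larger than $\lambda(\Sp^k)$ works in all dimensions. Indeed, the minimal cone $\cC_{k,l}$ over $\Sp^k\times\Sp^l$ is area-minimizing for large $l$, one of its sides is homotopy equivalent to $\Sp^k$, and $\Theta(\cC_{k,l})\to\lambda(\Sp^k)$ as $l\to\infty$; see \cite{IW}. The recent solution of the Solomon--Yau conjecture \cite{SY} shows that, in each dimension, the least density of a non-flat regular minimal hypercone is attained by one of the $\cC_{k,l}$. That bound needs no topological hypothesis, but it tends to $\sqrt2$ as $n\to\infty$. For fixed $k$ and large $n$ it is therefore smaller than ours. Already for $n=8$, the first dimension with non-isolated singularities, it is about $1.466$, which is less than $\lambda(\Sp^1)$ and $\lambda(\Sp^2)$. We do not remove the minimizing hypothesis from Theorem \ref{ConeThm}.

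Like \cite{IW}, \cite{HW} and \cite{BW}, we rely on a theorem of White \cite{WhiteTop}: if a monotone flow kills a $k$-dimensional homotopy class, then it has a singularity of Gaussian density at least $\lambda(\Sp^k)$. Ilmanen and White push a leaf of the Hardt--Simon foliation \cite{HS} through the cone by moving its boundary. When the link is singular, the moving boundary must cross the singular set. The class may then die next to the boundary, where monotonicity does not compare the flow with the cone.

We use monotone gradient flows of a \emph{weighted} area functional instead. Such flows also appear in the work of Bernstein and Wang \cite{BW}. Their weight $e^{|x|^2/4}$ is that of self-expanders. It takes the place of a boundary condition by holding the flow still far from the vertex, and it is compatible with Huisken's monotonicity formula. Their control at infinity uses the smoothness of the link. We build a different weight from the hypersurface itself. Its logarithm is roughly $\epsilon\min\{d/s,1\}$, where $d$ is the distance to the hypersurface and $s$ is a slowly varying length scale. A Hardy inequality shows that this weight keeps the flow close to the hypersurface at scale $s(x)$ around every point $x$. At that scale the weight hardly affects monotonicity. We take $s$ comparatively large near the origin, so that the flow can sweep across a small ball there, and extremely small where the hypersurface is closed up. The closing up uses Z.~Wang's smooth star-shaped resolution of a minimizing cone \cite{Wang}.

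Section \ref{FlowSec} collects what we need about monotone weighted flows. In Section \ref{ChangeSec} we construct the weight and control the topological change of its flow. In Section \ref{DensitySec} we close up a minimizing boundary and prove the main results. A smoothing lemma is proved in Appendix \ref{SmoothApp}.

\subsection*{Notation and conventions}
Balls $B_r(x)$ are open, and $B_r=B_r(0)$. The letter $C$ denotes constants that depend only on $n$. The perimeter measure of $F$ is $\mu_F$, its volume is $|F|$, and its outward normal is $\nu$. The scalar mean curvature $H$ is positive on the boundary of a ball, and $\mathbf H=-H\nu$.

We freely use the following standard facts about sets that are $a$-minimizing with $a$ bounded \cite[Part III]{Maggi}. The set, its complement and its boundary satisfy uniform density estimates. The boundary has $|\mathbf H|\leq a$ and so obeys the monotonicity formula. It is $C^1$ off a closed set of dimension at most $n-7$, and it is regular wherever a tangent cone lies in a half-space. Sequences subconverge in $L^1_{\mathrm{loc}}$, and the boundaries then converge as measures, locally in Hausdorff distance, and in $C^1$ near regular points of the limit.

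\section{Monotone weighted flows}\label{FlowSec}
In this section we record the properties of the flows used below. For a smooth function $f$ let
\[
P_f(F)=\int e^f\,d\mu_F.
\]
The gradient flow of $P_f$ has normal velocity $\mathbf H-\nabla^\perp f$. For $f=|x|^2/4$ it is the expander flow of \cite{BW}.

Fix a smooth nonincreasing function $\phi\geq0$ with $\phi=1$ on $[0,1/2]$ and $\phi=0$ on $[3/4,\infty)$, and set
\[
w_{x_0,r,\tau}(x)=\phi\Big(\frac{|x-x_0|}{r}\Big)^2(4\pi\tau)^{-n/2}e^{-|x-x_0|^2/4\tau}.
\]
The \emph{Gaussian density} of a flow of measures $\mu_t$ at $(x_0,t_0)$ is
\[
\Theta(x_0,t_0)=\lim_{\tau\downarrow0}\int w_{x_0,r,\tau}\,d\mu_{t_0-\tau}.
\]

\begin{prop}\label{FlowProp}
Let $f\in C^\infty(\R^{n+1})$ be constant outside $B_{11}$. Let $\Omega_0\Subset B_{11}$ be an open set with smooth boundary on which $H+\partial_\nu f<0$. Then there are open sets $\Omega_t\subset B_{12}$, $t>0$, such that the following hold with $\mu_t=\mu_{\Omega_t}$.
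\begin{enumerate}
\item\label{NestItem} The sets $\Omega_t$, $t\geq0$, increase with $t$ and are continuous in $L^1$.
\item\label{WaitItem} If $B_R(x)\cap\Omega_0=\emptyset$, then $x\notin\Omega_{t_1}$, where $t_1>0$ depends only on $n$, $R$ and a bound for $|\nabla f|$.
\item\label{MinItem} If $\Omega_0\subset F\subset\Omega_t$, then $P_f(\Omega_t)\leq P_f(F)$.
\item\label{BrakkeItem} For smooth $w\geq0$ with compact support in space,
\[
\frac{d}{dt}\int w\,d\mu_t\leq\int\Big(\partial_tw+\Div_{\partial\Omega_t}\nabla w+\frac{|\nabla^\perp w|^2}{w}+\frac14|\nabla f|^2w\Big)d\mu_t
\]
in the integrated sense.
\item\label{LimitItem} Let $\Omega_\infty=\bigcup_t\Omega_t$. Along a sequence $t\to\infty$, the $\mu_t$ converge to an integral varifold with support $\partial\Omega_\infty$ and $\mathbf H=\nabla^\perp f$.
\item\label{TopItem} If $0<t<t'$ and a map $\Sp^k\to\Omega_t$ is null-homotopic in $\Omega_{t'}$ but not in $\Omega_t$, then $\Theta(x_0,t_0)\geq\lambda(\Sp^k)$ for some $x_0$ and some $t_0\in[t,t']$.
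\end{enumerate}
\end{prop}

\begin{proof}
We use the following results on the level set flow $K_t$ of a smooth, strictly mean convex, compact domain $K_0$ in a closed Riemannian manifold.

By \cite{WhiteSize}, the $K_t$ are strictly nested, and their boundaries are the level sets of a continuous function. These boundaries form a multiplicity one Brakke flow, and each is smooth almost everywhere. Each $\partial K_t$ has least area among boundaries of sets lying between $K_t$ and $K_0$. As $t\to\infty$ they converge to a stationary integral varifold with support $\partial\bigcap_tK_t$.

By \cite{WhiteNature} and \cite{HH}, the singularities are of convex type in every dimension. Given this, White's theorem \cite{WhiteTop} applies; see also the appendix of \cite{IW}. It states that if a $k$-sphere in the complement of $K_t$ is null-homotopic in the complement of $K_{t'}$ but not in that of $K_t$, then at some time in $[t,t']$ a tangent flow is a multiplicity one shrinking cylinder over $\Sp^j$ with $1\leq j\leq k$.

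Now regard $B_{13}$ as a subset of a large flat torus $Y$, and give $Y\times\Sp^1$ the metric $|dx|^2+e^{2f}d\vartheta^2$. The perimeter of $F\times\Sp^1$ is $2\pi P_f(F)$, and $K_0=(Y\setminus\Omega_0)\times\Sp^1$ is strictly mean convex. By uniqueness, $K_t=(Y\setminus\Omega_t)\times\Sp^1$ for open sets $\Omega_t$. The mean convex barrier $\partial B_{12}$ gives $\Omega_t\subset B_{12}$. Comparison with spheres whose radii solve $R'=-n/R-\sup|\nabla f|$ gives \eqref{WaitItem}. Items \eqref{NestItem}, \eqref{MinItem} and \eqref{LimitItem} are restatements of the results above. So is \eqref{TopItem}, by \eqref{StoneEqn}, because the circle factor changes neither Gaussian densities nor the question whether a sphere in $\Omega_t$ is null-homotopic.

Finally, the mean curvature vector of $\partial K_t$ is $\mathbf v=\mathbf H-\nabla^\perp f$. Brakke's inequality with test function $e^{-f}w$ reads
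\[
\frac d{dt}\int w\,d\mu_t\leq\int(\partial_tw-w\mathbf H\cdot\mathbf v+\nabla w\cdot\mathbf v)\,d\mu_t.
\]
Add the identity $0=\int(\Div_{\partial\Omega_t}\nabla w+\nabla w\cdot\mathbf H)\,d\mu_t$ and put $\mathbf z=\mathbf H-\nabla^\perp w/w$. The integrand becomes
\[
\partial_tw+\Div_{\partial\Omega_t}\nabla w+\frac{|\nabla^\perp w|^2}{w}-w|\mathbf z|^2+w\,\mathbf z\cdot\nabla f,
\]
and \eqref{BrakkeItem} follows.
\end{proof}

We will use Huisken's monotonicity formula \cite{Huisken} in the following form.

\begin{lem}\label{MonoLem}
In Proposition \ref{FlowProp}, suppose that $|\nabla f|\leq L/r$ on $B_r(x_0)$ and that $\mu_t(B_r(x_0))\leq Lr^n$ for all $t$. Then for $0<\tau\leq\min\{t_0,r^2\}$,
\[
\Theta(x_0,t_0)\leq e^{L'\tau/r^2}\Big(\int w_{x_0,r,\tau}\,d\mu_{t_0-\tau}+\frac{L'\tau}{r^2}\Big),\qquad L'=L'(n,L).
\]
\end{lem}

\begin{proof}
Take $w=w_{x_0,r,t_0-t}$ in Proposition \ref{FlowProp}\eqref{BrakkeItem}. The sum of the first three terms vanishes on $B_{r/2}(x_0)$ and is at most $Cr^{-n-2}$ elsewhere. Hence $I=\int w\,d\mu_t$ satisfies $I'\leq L'r^{-2}(I+1)$. Integrate.
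\end{proof}

All of our area comparisons come from the next lemma.

\begin{lem}\label{CutLem}
Let $F$ and $G$ have locally finite perimeter in an open set $W$, and let $h$ be bounded. Suppose that, for every open $U\Subset W$, replacing $G$ by $F$ inside $U$ does not decrease $P_f(G)+\int_Gh$. Then for every nonnegative $w\in C_c^\infty(W)$,
\[
\int we^f\,d\mu_G+\int_Gwh\leq\int we^f\,d\mu_F+\int_Fwh+\int_{F\Delta G}e^f|\nabla w|.
\]
In particular, if $G$ is $a$-minimizing in $W$, then for every $F$,
\begin{equation}\label{CutEqn}
\int w\,d\mu_G\leq\int w\,d\mu_F+\int_{F\Delta G}(|\nabla w|+aw).
\end{equation}
\end{lem}

\begin{proof}
For almost every $c>0$, the replacement in $U=\{w>c\}$ creates new boundary only along $(F\Delta G)\cap\{w=c\}$. Integrate the resulting inequality in $c$ and use the coarea formula. For \eqref{CutEqn} take $f=0$ and $h=a(1-2\cdot\one_G)$.
\end{proof}

\section{Topological change of confined flows and density}\label{ChangeSec}
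In this section we enlarge a bounded set with small area ratios, without killing any $k$-sphere, until its boundary is in equilibrium with a prescribed small force near the origin.

A \emph{$\theta$-scale} is a smooth function $s\colon\R^{n+1}\to(0,\theta]$ that is constant outside $B_{10}$ and satisfies $|\nabla s|\leq\theta$. On the ball of radius $s(x)/(2\theta)$ about $x$, such a function lies between $s(x)/2$ and $2s(x)$. For a smooth function $h$, an \emph{$h$-bubble} is a bounded set $A$ that minimizes $P(A)+\int_Ah$ among bounded sets. It is $|h|$-minimizing in $\R^{n+1}$, and the regular part of its boundary is smooth with $H=-h$.

\begin{thm}\label{ChangeThm}
Let $1\leq k\leq n$ and $1<\Lambda<\lambda(\Sp^k)$. There are $\alpha,\theta_0,\varrho\in(0,1/8)$, depending only on $n$, $k$ and $\Lambda$, with the following property. Let $s$ be a $\theta_0$-scale that is constant on $B_1$, and let $0<\rho\leq\varrho s(0)$. Assume:
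\begin{itemize}
\item $A\subset B_{10}$ is an $h$-bubble that meets $B_\rho$, with $|h|\leq\alpha/s$ and
\begin{equation}\label{RatioEqn}
\mu_A(B_r(x))\leq\Lambda\omega_nr^n\qquad\text{for all $x$ and all $r\leq s(x)/2$};
\end{equation}
\item $b\in C_c^\infty(B_{\rho/2})$ satisfies $b\geq0$ and $|\nabla b|\leq\alpha/s(0)$, and $\partial A\cap\spt b$ consists of regular points at which $\partial_\nu b\geq0$.
\end{itemize}
Then for every open $U\supset\bar A$ and every $\eta>0$ there is an open set $\Omega\supset\bar A$ such that:
\begin{enumerate}
\item every map $\Sp^k\to A$ that is null-homotopic in $\Omega$ is null-homotopic in $U$;
\item in $B_{\rho/2}$, the set $\partial\Omega$ is the support of an integral varifold of mass at most $C\rho^n$ with
\[
|\mathbf H+\nabla^\perp b|\leq\sup_{B_\rho}|h|+\eta.
\]
\end{enumerate}
\end{thm}

The proof rests on three lemmas. In each of them $A$ is nonempty and bounded, and $d=\dist(\cdot,A)$. The first is a John property. Results of this kind go back to David and Semmes \cite{DS}.

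\begin{lem}\label{JohnLem}
There is $N=N(n)>1$ such that the following holds. Let $s$ be a $1$-scale and let $A$ be $(1/s)$-minimizing in $\R^{n+1}$. If $0<d(x)\leq s(x)/N$, then some path in $B_{Nd(x)}(x)\cap\{d\geq d(x)/N\}$ joins $x$ to a point where $d\geq2d(x)$.
\end{lem}

\begin{proof}
Take counterexamples with $N\to\infty$, and normalize them so that $x=0$ and $d(0)=1$. A subsequence converges to a set $A$ whose boundary is area-minimizing in $\R^{n+1}$, and the distance functions converge locally uniformly. Let $O$ be the component of $\R^{n+1}\setminus\bar A$ that contains $0$. It is enough to find a point of $O$ with $d>2$, since a path to it would contradict the choice of the sequence.

Suppose $d\leq2$ on $O$. The density estimates for $\partial A$ give $v(r):=|O\cap B_r|\leq Cr^n$ for $r\geq1$. On the other hand, comparing $A$ with $A\cup(O\cap B_r)$ gives $P(O;B_r)\leq v'(r)$ for almost every $r$. The isoperimetric inequality then yields $v^{n/(n+1)}\leq Cv'$. Hence $v(r)\geq r^{n+1}/C$, which is a contradiction.
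\end{proof}

The second lemma is a Hardy inequality. It converts a penalty on area into a bound on volume.

\begin{lem}\label{HardyLem}
There are $C_0>1$ and $\theta_1,\kappa_0\in(0,1/8)$, depending only on $n$, such that the following holds. Let $s$ be a $\theta_1$-scale, let $A$ be $(1/s)$-minimizing in $\R^{n+1}$, and let $G\supset\bar A$ be a bounded open set of finite perimeter. If $V:=\int_{G\setminus A}s^{-n-1}\leq\kappa_0$, then
\[
V\leq C_0\int\min\{d/s,1\}\,s^{-n}\,d\mu_G.
\]
\end{lem}

\begin{proof}
For $z\notin\bar A$ put $r(z)=\frac12\min\{d(z),s(z)/N\}$. Call a ball $B_r(z)$ \emph{balanced} if $r\leq r(z)$ and $G$ fills exactly half of its volume. Choose $\kappa_0$ so small that $G$ fills less than half of $B_{r(z)}(z)$ whenever $d(z)\geq s(z)/N$.

We claim that for each $x\in G\setminus\bar A$ there is a balanced ball $B_r(z)$ with $|x-z|\leq4N^2r$. If $G$ fills at most half of $B_{r(x)}(x)$, then some concentric ball is balanced, because $G$ is open. Otherwise, apply Lemma \ref{JohnLem} repeatedly to get paths through points $x=x_0,x_1,\dots$ with $d(x_{l+1})\geq2d(x_l)$. Stop at the first point where $d=s/N$. This happens eventually since $s$ is bounded. A point $z$ on the path that starts at $x_l$ satisfies
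\[
|z-x|\leq2Nd(x_l)\leq2N^2d(z)=4N^2r(z).
\]
The set $G$ fills more than half of $B_{r(z)}(z)$ at the start and less than half at the end. So one of these balls is balanced, which proves the claim.

On a balanced ball we have $\min\{d,s\}\geq r$. The relative isoperimetric inequality therefore gives
\[
r^{n+1}s(z)^{-n-1}\leq C\int_{B_r(z)}\min\{d/s,1\}\,s^{-n}\,d\mu_G.
\]
By Vitali's covering lemma there are disjoint balanced balls whose dilates by the factor $20N^2$ cover $G\setminus\bar A$. If $\theta_1$ is small, then $s$ is comparable to $s(z)$ on each dilate. Summing over these balls proves the lemma.
\end{proof}

The third lemma supplies smooth initial data. It is proved in Appendix \ref{SmoothApp}.

\begin{lem}\label{SmoothLem}
Let $A$ be an $h$-bubble. There are open sets $\Omega^m$ with smooth boundary such that:
\begin{enumerate}
\item $\bar A\subset\Omega^m\subset\{d<1/m\}$;
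\item $\mu_{\Omega^m}\to\mu_A$ weakly;
\item $H\leq|h|+1/m$ on $\partial\Omega^m$;
\item if $x_m\in\partial\Omega^m$ converge to a regular point of $\partial A$, then the normals converge as well.
\end{enumerate}
\end{lem}

We can now prove the main result of this section.

\begin{proof}[Proof of Theorem \ref{ChangeThm}]
Let $\epsilon\in(0,1/10)$ and $\kappa\in(0,\kappa_0)$ be constants, to be fixed in Step 4. Set
\[
\alpha=\frac{\epsilon}{8C_0},\qquad\theta_0=\min\Big\{\theta_1,\frac{\alpha}{3n}\Big\}.
\]
The constant $\varrho$ is fixed in Step 3 in terms of $n$ and $\kappa$. Let $\Omega^m$ be given by Lemma \ref{SmoothLem}. Below, $m$ is large, and $o(1)$ denotes a quantity that tends to $0$ as $m\to\infty$ with all other data fixed, uniformly in time.

\smallskip
\emph{Step 1: The weight.} Put $d'=\dist(\cdot,A\cup B_\rho)$ and
\[
f_*=\epsilon\min\{d'/s,1\}-b.
\]
Note that $0\leq b\leq\alpha\rho/s(0)$. We claim that there is a smooth $f=f^m$, constant outside $B_{11}$, such that
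\begin{gather}
|f-f_*|\leq1/m,\qquad|\nabla f|\leq C/s,\qquad H+\partial_\nu f<0\ \text{ on }\partial\Omega^m,\label{WeightEqn}\\
|\nabla(f+b)|\leq\sup_{B_\rho}|h|+o(1)\ \text{ on }B_{\rho/2}.\label{InnerEqn}
\end{gather}
Mollify the first term of $f_*$. This gives a smooth $\tilde f$ with $|\tilde f-f_*|<1/(2m)$, with $|\nabla\tilde f|\leq C/s$, and with $\tilde f=-b$ on $B_{3\rho/4}$. Choose a smooth function $q$ on $\partial\Omega^m$ with
\[
(H+\partial_\nu\tilde f)^+<q<(H+\partial_\nu\tilde f)^++1/m.
\]
By Lemma \ref{SmoothLem} and the hypothesis on $b$, we have $q\leq C/s$ everywhere and $q\leq\sup_{B_\rho}|h|+o(1)$ in $B_{3\rho/4}$. Let $\xi\in C_c^\infty(\R)$ be odd, with $\xi'(0)=1$ and $|\xi'|\leq1$. In a tubular neighborhood of $\partial\Omega^m$ define
\[
f(y+u\nu(y))=\tilde f(y+u\nu(y))-\delta q(y)\xi(u/\delta),\qquad y\in\partial\Omega^m,
\]
and put $f=\tilde f$ elsewhere. For sufficiently small $\delta$ this function satisfies \eqref{WeightEqn} and \eqref{InnerEqn}. Also $|f|\leq2\epsilon$.

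Let $\Omega_t$ be the flow of Proposition \ref{FlowProp} with $\Omega_0=\Omega^m$. The bound for $|\nabla f|$ does not depend on $m$. So Proposition \ref{FlowProp}\eqref{WaitItem} gives a time $t_1>0$, independent of $m$, with
\begin{equation}\label{WaitEqn}
\Omega_{t_1}\subset U.
\end{equation}

\smallskip
\emph{Step 2: Area comparison.} By Proposition \ref{FlowProp}\eqref{MinItem}, Lemma \ref{CutLem} applies with $G=\Omega_t$, $F=\Omega_0$ and no volume term. Since $f\leq o(1)$ on $\partial\Omega_0$ and $\mu_0\to\mu_A$, we obtain
\begin{equation}\label{CompEqn}
\int we^f\,d\mu_t\leq\int w\,d\mu_A+2\int_{\Omega_t\setminus A}|\nabla w|+o(1)
\end{equation}
for every smooth $w\geq0$. The error is uniform when $w$ ranges over a compact subset of $C^0(\bar B_{12})$. Taking cutoff functions for $w$ and using \eqref{RatioEqn} gives, for all $x$ and $t$,
\begin{equation}\label{MassEqn}
\mu_t(B_{s(x)/4}(x))\leq Cs(x)^n,\qquad\mu_t(B_{3\rho})\leq C\rho^n.
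\end{equation}

\smallskip
\emph{Step 3: Confinement.} We claim that
\begin{equation}\label{ConfineEqn}
V(t):=\int_{\Omega_t\setminus A}s^{-n-1}\leq\kappa\qquad\text{for all }t\geq0.
\end{equation}
Take $w=s^{-n}$, so that $|\nabla w|\leq n\theta_0s^{-n-1}$. Use this $w$ in \eqref{CompEqn}, and also in \eqref{CutEqn} with $G=A$ and $F=\Omega_t$. Adding the two inequalities gives
\[
\int(e^f-1)s^{-n}\,d\mu_t\leq(\alpha+3n\theta_0)V(t)+o(1)\leq2\alpha V(t)+o(1).
\]
We have $e^f-1\geq f_*-1/m$, and the total mass of $\mu_t$ is bounded independently of $m$ and $t$. By \eqref{MassEqn} and the bound for $b$, it follows that
\[
\int\min\{d'/s,1\}\,s^{-n}\,d\mu_t\leq\frac{2\alpha}{\epsilon}V(t)+C\varrho^{n+1}+o(1).
\]
Because $A$ meets $B_\rho$, we have $d(x)\leq|x|+\rho$. Thus $d\leq2d'$ outside $B_{3\rho}$ and $d\leq4\rho$ inside it. At any time when $V(t)\leq\kappa$, Lemma \ref{HardyLem} and \eqref{MassEqn} now give
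\[
V(t)\leq\frac{4C_0\alpha}{\epsilon}V(t)+C\varrho^{n+1}+o(1)=\frac12V(t)+C\varrho^{n+1}+o(1).
\]
Fix $\varrho$ so that $C\varrho^{n+1}\leq\kappa/8$. Then $V(t)\leq\kappa$ implies $V(t)\leq\kappa/2$. Since $V$ is continuous and $V(0)=o(1)$, this proves \eqref{ConfineEqn}.

\smallskip
\emph{Step 4: Gaussian densities.} Let $x_0\in\bar B_{12}$ and $t_0\geq t_1$. Put
\[
r=s(x_0)/4,\qquad\tau=\min\{t_0,\epsilon r^2\},\qquad w=w_{x_0,r,\tau}.
\]
Both $r$ and $\tau$ have positive lower bounds independent of $m$. So these functions $w$ lie in a fixed compact subset of $C^1(\bar B_{12})$. Each is a nonincreasing function of $|x-x_0|$, and therefore \eqref{RatioEqn} gives $\int w\,d\mu_A\leq\Lambda$.

Apply \eqref{CompEqn} at time $t_0-\tau$. If $\tau=t_0$, the volume term is $o(1)$. Otherwise $\tau=\epsilon r^2$, and by \eqref{ConfineEqn} the volume term is at most $C\epsilon^{-(n+1)/2}\kappa$. By \eqref{WeightEqn} and \eqref{MassEqn}, Lemma \ref{MonoLem} applies with $L=C$. We conclude that
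\[
\Theta(x_0,t_0)\leq e^{C\epsilon}\big(\Lambda+C\epsilon+C\epsilon^{-(n+1)/2}\kappa+o(1)\big).
\]
Fix first $\epsilon$ and then $\kappa$, in terms of $n$, $k$ and $\Lambda$, so that the right side is less than $\lambda(\Sp^k)$ for large $m$.

\smallskip
\emph{Step 5: Conclusion.} Fix a large $m$ and let $\Omega=\Omega_\infty$. A null-homotopy in $\Omega$ has compact image, so it lies in some $\Omega_{t'}$. By Step 4 and Proposition \ref{FlowProp}\eqref{TopItem}, a map $\Sp^k\to A$ that is null-homotopic in $\Omega_{t'}$ is null-homotopic in $\Omega_{t_1}$. With \eqref{WaitEqn} this proves (1). Assertion (2) follows from Proposition \ref{FlowProp}\eqref{LimitItem}, \eqref{InnerEqn} and \eqref{MassEqn}.
\end{proof}

\section{Density of area-minimizing hypersurfaces}\label{DensitySec}
In this section we prove the main results. Throughout, $\cE$ is an open cone whose boundary $\cC$ is a nonempty area-minimizing hypercone. We need the following theorem of Z.~Wang \cite[Theorem 1.1]{Wang}.

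\begin{lem}\label{LeafLem}
There is a smooth, properly embedded, area-minimizing hypersurface $S\subset\cE$ that is a radial graph over $\cE\cap\Sp^n$ and has $\cC$ as its tangent cone at infinity.
\end{lem}

It follows that, for $c>0$, the open sets $D_c=\{tx:x\in S,\ t>c\}$ have smooth area-minimizing boundaries with area ratios at most $\Theta(\cC)$. Their closures lie in $\cE$, and they exhaust $\cE$ as $c\to0$.

Theorem \ref{ChangeThm} concerns bounded sets. The next proposition replaces a minimizer that is close to $\cE$ by a bounded subset, while retaining a given compact set and nearly retaining the area ratios.

\begin{prop}\label{CloseProp}
Let $1<\Lambda_1<\Lambda_2$ and $\alpha,\theta_0,\varrho\in(0,1/8)$. Let $E_i\subset B_{20}$ be $\sigma_i$-minimizing in $B_{20}$, where $0<\sigma_i\to0$. Suppose that $E_i\to\cE$ in $B_{20}$ and that $\partial E_i$ has area ratio at most $\Lambda_1$ in every ball contained in $B_{20}$. Let $\Gamma_i\subset E_i\cap B_{1/2}$ be compact.

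Then there are $\theta\leq\theta_0$ and $\rho\leq\varrho\theta/2$ such that, for all large $i$, there are a $\theta$-scale $s_i$ and an $h_i$-bubble $A_i\subset B_{10}$ satisfying:
\begin{enumerate}
\item $s_i=\theta/2$ on $B_1$, $|h_i|\leq\alpha/s_i$, and $\sup_{B_\rho}|h_i|\to0$;
\item $\bar A_i\subset E_i$;
\item $\mu_{A_i}(B_r(x))\leq\Lambda_2\omega_nr^n$ for all $x$ and all $r\leq s_i(x)/2$;
\item $\Gamma_i\subset A_i$, and $A_i\to\cE$ in $B_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Decrease $\alpha$ so that $e^\alpha(1+\alpha)^n\Lambda_1<\Lambda_2$. We will choose the following positive parameters small, in this order: $\kappa$, $\theta$, $\rho$, $c$. Then we take $i$ large. After fixing $i$ we choose a small number $s_*$, and finally a function $\psi$. We write $E$ for $E_i$.

\smallskip
\emph{Step 1: The bubble.} For large $i$ we have $D_c\cap B_{10}\subset E$. Choose an open set $D'\subset D_c\cap B_{10}$ with smooth boundary that agrees with $D_c$ in $B_9$. It is $a'$-minimizing in $\R^{n+1}$ for some constant $a'$, as one sees by extending its normal to a vector field of length at most $1$ and applying the divergence theorem. Put
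\[
T=D'\cup(E\cap B_5),\qquad Z=(E\setminus D_c)\cap(B_6\setminus B_4).
\]
Then $T$ is an open subset of $E$.

Choose a $\theta$-scale $s$ with $s_*\leq s\leq\theta/2$ such that
\[
s=\theta/2\ \text{ on }B_1\cup(B_6\setminus B_4),\qquad s=s_*\ \text{ on }(B_3\setminus B_2)\cup(\R^{n+1}\setminus B_7).
\]
Choose a smooth $\zeta$ with $\sqrt{\sigma_i}\leq\zeta\leq1$ that equals $\sqrt{\sigma_i}$ on $B_\rho$ and $1$ outside $B_{2\rho}$. Then $\alpha\zeta/s\geq2\sigma_i$ for large $i$. Let $\psi\in C_c^\infty(T)$ satisfy $0\leq\psi\leq1$, and set
\[
h=\frac{\alpha\zeta}{s}(1-2\psi).
\]
Item (1) holds for this $h$. In what follows, $o(1)$ denotes a quantity that tends to $0$ as $\psi\to\one_T$ in $L^1$.

Since $h>0$ outside $B_{10}$, and intersecting with a ball does not increase perimeter, there is an $h$-bubble $A\subset B_{10}$.

To prove (2), let $v$ be a vector so small that $\spt\psi+v\subset E$ and $|v|<1$. The translate $A'=A+v$ is a bubble for the function $h(\cdot-v)$, which is at least $2\sigma_i$ outside $E$. Comparing $A'$ with $A'\cap E$, and $E$ with $E\cup A'$, and using the submodularity of perimeter, we get
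\[
2\sigma_i|A'\setminus E|\leq P(A'\cap E)-P(A')\leq P(E;B_{12})-P(E\cup A';B_{12})\leq\sigma_i|A'\setminus E|.
\]
So $A+v\subset E$ for all small $v$, and (2) follows.

\smallskip
\emph{Step 2: The bubble is close to $T$.} Let $T_1=E$, $T_2=D_c$ and $T_3=D'$. These sets are $a_j$-minimizing in $B_{20}$, with $a_1=\sigma_i$, $a_2=0$ and $a_3=a'$. Apply Lemma \ref{CutLem} to $G=A$ and $F=T_j$, apply \eqref{CutEqn} to $G=T_j$ and $F=A$, and add. For nonnegative $w\in C_c^\infty(B_{20})$ this gives
\begin{equation}\label{TwoEqn}
\int wh(\one_A-\one_{T_j})\leq\int_{A\Delta T_j}(2|\nabla w|+a_jw).
\end{equation}

Fix nonnegative $\chi_1,\chi_2,\chi_3\in C_c^\infty(B_{20})$ whose sum is $1$ on $B_{10}$, supported in $B_6$, in $B_9\setminus\bar B_4$, and outside $B_7$, respectively. On $\spt\chi_j$ the sets $T_j$ and $T$ differ only within $Z$. Moreover, $h(\one_A-\one_T)$ tends in $L^1$ to $\alpha\zeta s^{-1}\one_{A\Delta T}$, in the sense that the difference has norm $o(1)$. Take $w=\chi_js^{-n}$ in \eqref{TwoEqn} and sum over $j$ to obtain
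\[
\int_{A\Delta T}\alpha\zeta s^{-n-1}\leq(C\theta+a's_*)\int_{A\Delta T}s^{-n-1}+C\int_Zs^{-n-1}+o(1).
\]
We require $C\theta+a's_*\leq\alpha/2$. Since $\zeta=1$ outside $B_{2\rho}$, it follows that
\[
\int_{(A\Delta T)\cup Z}s^{-n-1}\leq C(\rho/\theta)^{n+1}+C\alpha^{-1}\theta^{-n-1}|Z|+o(1).
\]
As $i\to\infty$, the volume $|Z|$ tends to $|(\cE\setminus D_c)\cap(B_6\setminus B_4)|$, which is small with $c$. So we can arrange that
\begin{equation}\label{NearEqn}
\int_{(A\Delta T)\cup Z}s^{-n-1}\leq\kappa.
\end{equation}

\smallskip
\emph{Step 3: Area ratios.} Fix $x$ and let $r=s(x)/2$. Take $j=1$ if $|x|\leq5$, take $j=2$ if $5<|x|\leq7$, and take $j=3$ otherwise. Then $\partial T_j$ has area ratio at most $\Lambda_1$ in $B_{(1+\alpha)r}(x)$. For $j=3$ this holds when $s_*$ is small, because $\partial D'$ is smooth and compact and $\Lambda_1>1$. By \eqref{NearEqn},
\[
|(A\Delta T_j)\cap B_{2r}(x)|\leq C\kappa r^{n+1}.
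\]
Use \eqref{CutEqn} with $G=A$, $F=T_j$ and a cutoff function for $B_r(x)$ supported in $B_{(1+\alpha)r}(x)$. This gives
\[
\mu_A(B_r(x))\leq\big((1+\alpha)^n\Lambda_1+C\alpha^{-1}\kappa\big)\omega_nr^n.
\]
On $B_r(x)$ we have $|h|\leq\alpha/r$. By the monotonicity formula, the area ratios at smaller radii exceed the one at radius $r$ by at most the factor $e^\alpha$. So (3) holds if $\kappa$ is small.

\smallskip
\emph{Step 4: The bubble contains $\Gamma_i$.} Use \eqref{TwoEqn} with $j=1$ and a cutoff function for $B_2$ supported in $B_3$. Recall that $T=E$ in $B_3$ and that $\alpha\zeta/s\geq2\sigma_i$. With \eqref{NearEqn} we get
\[
\sigma_i|(A\Delta E)\cap B_2|\leq C|(A\Delta E)\cap(B_3\setminus B_2)|+o(1)\leq C\kappa s_*^{n+1}+o(1).
\]
Hence, for fixed $i$, we can make $|(A\Delta E)\cap B_2|$ as small as we like by choosing $s_*$ and then $\psi$. In $B_1$ the set $A$ is $(2\alpha/\theta)$-minimizing, whatever these choices are. The density estimates for its complement then force $\Gamma_i\subset A$. We may also require $|(A\Delta E)\cap B_2|<1/i$, which proves (4).
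\end{proof}

It remains to check that a small force applied at one regular point moves the whole hypersurface off the vertex. We use two forms of the strong maximum principle.

\begin{itemize}
\item (Solomon--White \cite{SW}, White \cite{WhiteMax}.) Let the support of a stationary codimension one varifold lie in a region whose boundary is smooth, connected and weakly mean convex. If the support touches that boundary, then the boundary is minimal.
\item (Ilmanen \cite[Theorem A]{Ilmanen}.) If the supports of two stationary $n$-varifolds in an $(n+1)$-manifold meet in a set of $\cH^{n-2}$-measure zero, then they are disjoint. If such a support is connected and its singular set has $\cH^{n-2}$-measure zero, then its regular part is connected.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{LocalThm}]
By \eqref{StoneEqn} it suffices to treat $j=k$, and we may assume $\Lambda\geq1$. Fix $\Lambda<\Lambda_1<\Lambda_2<\lambda(\Sp^k)$. Suppose the theorem fails. Then there are $\sigma_i\to0$, sets $E_i$ satisfying the hypotheses with $\sigma=\sigma_i$, and maps $\gamma_i\colon\Sp^k\to E_i\cap B_{\sigma_i}$ that are not null-homotopic in $E_i$.

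Each $\partial E_i$ meets $B_{\sigma_i}$. So a subsequence converges to an area-minimizing boundary through $0$. Let $\cC=\partial\cE$ be a tangent cone of this limit at $0$. Pass to a diagonal subsequence, dilate, intersect with $B_{20}$, and rename $\sigma_i$. We may then assume in addition that $E_i\subset B_{20}$ is $\sigma_i$-minimizing in $B_{20}$ and that $E_i\to\cE$. By monotonicity, all area ratios of $\partial E_i$ in $B_{20}$ are at most $\Lambda_1$ for large $i$.

Let $\alpha,\theta_0,\varrho$ be the constants of Theorem \ref{ChangeThm} for $\Lambda_2$. Apply Proposition \ref{CloseProp} with $\Gamma_i=\gamma_i(\Sp^k)$ to obtain $\theta$, $\rho$, $s_i$, $h_i$ and $A_i$.

Pick a regular point $p$ of $\cC$ in $B_{\rho/4}\setminus\{0\}$. For small $\ell>0$ put $p'=p+\ell\nu(p)$. Then $\bar B_{2\ell}(p')$ lies in $B_{\rho/2}\setminus\{0\}$, it meets $\cC$ only in regular points, and at these points $(p'-x)\cdot\nu(x)>0$. Let $b\geq0$ be a smooth nonincreasing function of $|x-p'|$, supported in $B_{2\ell}(p')$, with $|\nabla b|\leq2\alpha/\theta$ and $\nabla b(p)\neq0$. Then
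\begin{equation}\label{PushEqn}
\partial_\nu b\geq0\ \text{ on }\cC\cap\spt b,\qquad\partial_\nu b(p)>0.
\end{equation}
The $\partial A_i$ converge to $\cC$ in $C^1$ near $\bar B_{2\ell}(p')$. Hence $\partial_\nu b\geq0$ on $\partial A_i\cap\spt b$ for large $i$ as well.

We may therefore apply Theorem \ref{ChangeThm} to $A_i$, with $U=E_i$ and $\eta=1/i$. Let $\Omega_i\supset\bar A_i$ be the resulting set. By the first conclusion of that theorem, $\gamma_i$ is not null-homotopic in $\Omega_i$. So $B_{\sigma_i}\not\subset\Omega_i$, and $\partial\Omega_i$ meets $B_{\sigma_i}$.

By the second conclusion and Allard's compactness theorem \cite{Allard}, the varifolds supported on the $\partial\Omega_i$ subconverge in $B_{\rho/2}$ to an integral varifold with $\mathbf H=-\nabla^\perp b$. This limit is stationary in the metric $g=e^{-2b/n}|dx|^2$. Let $X$ be its support. The monotonicity formula gives $0\in X$. Every compact subset of $\cE\cap B_1$ eventually lies in $A_i\subset\Omega_i$, so $X\cap\cE=\emptyset$.

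By Ilmanen's theorem, the regular part of $\cC\cap B_{\rho/2}$ is connected. By \eqref{PushEqn}, the complement of $\cE$ is weakly mean convex for $g$ along this regular part, and strictly so at $p$. Thus, by the Solomon--White principle, $X$ contains no regular point of $\cC$. Consequently $\cH^{n-2}(X\cap\cC)=0$. Near the origin $b$ vanishes, so there both $X$ and $\cC$ are supports of stationary varifolds in the Euclidean metric. By Ilmanen's theorem they are disjoint there. This contradicts $0\in X\cap\cC$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
For (1), choose $\Lambda$ between $\Theta(\partial E,x)$ and $\lambda(\Sp^k)$. For small $r$, the set $r^{-1}(E-x)\cap B_1$ is $(ar)$-minimizing and satisfies the hypotheses of Theorem \ref{LocalThm}.

For (2), let $\Lambda$ be the density at infinity. The image of a given map from $\Sp^j$ to $E$ lies in $B_{\sigma R}$ for large $R$. Apply Theorem \ref{LocalThm} to $R^{-1}E\cap B_1$. The same argument applies to $\R^{n+1}\setminus\bar E$.
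\end{proof}

\begin{proof}[Proof of Theorem \ref{ConeThm}]
The cone may be an integral current or a flat chain mod $2$. Suppose that $\Theta(\cC)<\lambda(\Sp^k)$. In particular $\Theta(\cC)<2$, so $\cC$ is the multiplicity one boundary of a perimeter-minimizing cone. Its density at infinity is $\Theta(\cC)$. By Corollary \ref{MainCor}(2), every component of its complement has trivial $k$-th homotopy group.
\end{proof}

\appendix

\section{Smoothing of bubbles}\label{SmoothApp}
We prove Lemma \ref{SmoothLem}. Smoothing equidistant hypersurfaces in this way is an idea of Gromov \cite{Gromov}, and the patching is that of Richberg \cite{Richberg}. We give the details because we also need the areas to converge.

Fix a small $\eta>0$. Let $\delta\in(0,\eta)$ be so small that $h$ varies by less than $\eta$ over distances $2\delta$ near $A$. Put $W=\{\eta\delta\leq d\leq\delta\}$.

\smallskip
\emph{Local supports.} Let $x\in W$, and let $y\in\partial A$ be a nearest point. A ball touches $A$ from outside at $y$, so $y$ is regular. Bend a small piece of $\partial A$ near $y$ into $A$, keeping it tangent at $y$ and slightly increasing its principal curvatures $\kappa_l$. The distance to this piece is smooth near $x$, is at least $d$, and equals $d$ at $x$. At $x$ its level set has mean curvature
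\[
\sum_l\frac{\kappa_l}{1+d(x)\kappa_l}\leq\sum_l\kappa_l.
\]
Add a small multiple of $|\cdot-x|^2$, subtract a much smaller positive constant, and modify the result away from $x$ where it already exceeds $d$. We obtain a function $v$, smooth near $W$, with $v(x)<d(x)$ and $v>d-\eta\delta$ on $W$. Moreover, we can arrange that at each $z\in W$ with $v(z)\leq d(z)$,
\begin{equation}\label{SupportEqn}
|z-y|<2\delta,\qquad|\nabla v(z)-\nu(y)|<\eta,\qquad H_v(z)<|h(z)|+2\eta.
\end{equation}
Here $H_v$ is the mean curvature of the level set of $v$.

By compactness, finitely many such functions $v_1,\dots,v_J$ satisfy $\min_jv_j<d$ on $W$. By Sard's and Fubini's theorems, we may add small constants to them so that, for almost every $c$, the hypersurfaces $\{v_j=c\}$ are in general position in $W$. That is, at each point the gradients of those $v_j$ that equal $c$ are linearly independent. Call such $c$ \emph{generic}.

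\smallskip
\emph{Patching.} For large $\beta$ put
\[
u=-\beta^{-1}\log\sum_je^{-\beta v_j},\qquad p_j=e^{-\beta(v_j-u)}.
\]
Then $\sum_jp_j=1$ and $\nabla u=\sum_jp_j\nabla v_j$. As $\beta\to\infty$, we have $u\to\min_jv_j$ uniformly on $W$, and $p_j\to0$ uniformly where $v_j\geq d$. Where $\nabla u\neq0$, let $\Pi$ be the orthogonal projection onto the tangent space of the level set of $u$. Differentiating gives
\begin{equation}\label{PatchEqn}
|\nabla u|\,H_u=\sum_jp_j\tr(\Pi\nabla^2v_j)-\beta\sum_jp_j|\Pi\nabla v_j|^2.
\end{equation}

Fix a generic $c\in I:=(\eta\delta,(1-2\eta)\delta)$. Consider points of $W\cap\{u=c\}$ along a sequence $\beta\to\infty$, and pass to a subsequence so that the points and the $p_j$ converge. Only indices with $v_j=c$ at the limit point can have positive limiting weight. By general position, $\nabla u$ has a nonzero limit. If two limiting weights are positive, then the last sum in \eqref{PatchEqn} has a positive limit, and so $H_u\to-\infty$. If only one is positive, say that of $v_j$, then $\limsup H_u\leq H_{v_j}$.

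It follows that, for all large $\beta$, the open set
\[
\Omega=\{d<\eta\delta\}\cup(W\cap\{u<c\})
\]
has smooth boundary $W\cap\{u=c\}$, and that $H\leq|h|+3\eta$ there. Clearly $\bar A\subset\Omega\subset\{d<\delta\}$. By \eqref{SupportEqn}, the vector $\nabla u(z)$ is within $2\eta$ of a convex combination of normals to $\partial A$ at points within $2\delta$ of $z$. This yields items (1), (3) and (4) of the lemma as $\eta\to0$.

\smallskip
\emph{Area.} Each point of $W$ has the form $y+t\nu(y)$, where $y$ is a nearest point and $t\leq\delta$. The Jacobian of this parametrization is a product of nonnegative factors $1+t\kappa_l$, where now the $\kappa_l$ are the principal curvatures of $\partial A$. So it is at most $e^{tH(y)}$. Hence, for small $\delta$,
\[
|W|\leq(1+\eta)\,\delta\,P(A).
\]
For large $\beta$ we have $|\nabla u|\leq1+2\eta$ on $W$. The coarea formula and Fatou's lemma then give
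\[
\int_I\liminf_{\beta\to\infty}\cH^n(W\cap\{u=c\})\,dc\leq(1+2\eta)|W|.
\]
So we can choose a generic $c$ and an arbitrarily large $\beta$ with $P(\Omega)\leq(1+C\eta)P(A)$. As $\eta\to0$, the sets $\Omega$ converge to $A$ in $L^1$. Together with the lower semicontinuity of perimeter, this gives item (2). \qed

\end{document}
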